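\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,fullpage}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\T}{\mathbb T}
\newcommand{\bbS}{\mathbb S}\newcommand{\E}{\mathbb E}
\newcommand{\cB}{\mathcal B}\newcommand{\cD}{\mathcal D}\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}\newcommand{\cO}{\mathcal O}\newcommand{\cR}{\mathcal R}
\newcommand{\DD}{\mathscr D}\newcommand{\eps}{\varepsilon}\newcommand{\vt}{\vartheta}
\DeclareMathOperator{\dv}{div}\DeclareMathOperator{\dist}{dist}

\title{L\'evy limits for a Hamiltonian fast-slow system:\\
the linear Boltzmann equation in a perfect crystal}
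\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the fully coupled fast-slow system
\[
\dot x=p,\qquad \dot p=\tfrac12\eps\nabla V(x),\qquad x\in\T^2,
\]
where $V$ is subharmonic away from an attracting singularity $|x|^{-s}$. It describes a particle of energy $1/\eps$ in a planar crystal with untruncated long-range forces. Only the initial condition is random, and the uncoupled fast dynamics is integrable.

For every $s\in(\frac12,2)$, we prove that the velocity converges, on the timescale $\eps^{-1/s}$, to a decorated L\'evy process on the circle with index $\alpha=1/s$. This is the whole range of exponents for which that process exists. Consequently the particle density obeys the linear Boltzmann equation without angular cutoff, although that equation is known to fail for periodic hard scatterers. For a lattice of Coulomb centres, the direction of motion converges to a Cauchy process.
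\end{abstract}

\tableofcontents

\section{Introduction}

Deterministic homogenisation seeks to explain how stochastic equations arise from equations of motion that contain no noise. This paper derives a L\'evy process from Newton's equations for a particle in a crystal.

\subsection{Background on L\'evy limits for fast-slow systems}

Gottwald and Melbourne~\cite{GM} and Chevyrev, Friz, Korepanov and Melbourne~\cite{CFKM} obtained Marcus equations driven by stable processes as limits of fast-slow maps. Chevyrev, Korepanov and Melbourne~\cite{CKM} showed that in general the limit must remember the path followed during each jump. They developed a space of \emph{decorated paths} for this purpose, and applied it to billiards with flat cusps.

These systems are skew products: a chaotic fast variable evolves autonomously and drives the slow one. In mechanics the coupling normally acts in both directions. Fully coupled limit theorems such as~\cite{Dolgopyat,CD} give diffusions, and rely on strong mixing of the fast dynamics with the slow variable frozen. In the system considered here, the frozen dynamics is a linear flow on a torus. All the chaos is created by the coupling.

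\subsection{The Lorentz gas}

In 1905, Lorentz proposed that particles moving among small fixed scatterers are described by the linear Boltzmann equation. This was proved for random scatterers of finite range in~\cite{Gallavotti,Spohn,BBS}. For long-range forces in random media, see~\cite{DP,Ayi,NSV}.

For a periodic array of hard scatterers, Golse~\cite{Golse} proved that no linear Boltzmann equation holds. The correct limit, in which position and velocity do not form a Markov process, was found by Marklof and Str\"ombergsson~\cite{MS11}; see also~\cite{CG}. Their general theory~\cite{MS} requires potentials of compact support.

The ions of a crystal, however, attract an electron with a long-range force. Knauf~\cite{Knauf} observed that for many planar periodic potentials with Coulomb singularities, motion at a fixed high energy is a geodesic flow of negative curvature, and hence is diffusive. The kinetic limit is the limit of infinite energy, where this hyperbolicity degenerates. Nobbe~\cite{Nobbe} studied it heuristically and numerically. We know of no earlier kinetic limit theorem for a periodic array with power-law forces.

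\subsection{A particle in a crystal}

Consider $\ddot q=\nabla V(q)$ at energy $E=\frac12|\dot q|^2-V(q)$, where $V$ is $\Z^2$-periodic. Set $\eps=1/E$ and rescale time by $\sqrt{2E}$. This gives
\begin{equation}\label{eq:fs}
\dot x=p,\qquad \dot p=\tfrac12\eps\nabla V(x),\qquad |p|^2=1+\eps V(x).
\end{equation}
We write $p=|p|v$, where $v=v(\theta)=(\cos\theta,\sin\theta)$.

\begin{example}\label{ex}
For $s\in(\frac12,2)$, the potential of a lattice of attracting centres is
\[
V(x)=|x|^{-s}+\lim_{N\to\infty}\sum_{0<|m|_\infty\le N}\big(|x-m|^{-s}-|m|^{-s}\big).
\]
Deflections of order one occur within distance $\rho=\eps^{1/s}$ of the lattice, so $E\to\infty$ is a Boltzmann--Grad limit. The case $s=1$ is the Coulomb, or Newtonian, crystal.
\end{example}

For the Coulomb crystal our results take an explicit form.

\begin{thm}\label{thm:Coulomb}
Take $s=1$ in Example~\ref{ex}, and let $(x(0),\theta(0))$ have any fixed probability density on $\T^2\times\bbS^1$. As $\eps\to0$, the finite-dimensional distributions of $\theta(t/\eps)\in\bbS^1$ converge to those of a Cauchy process. In the variables $(\eps t,\eps x,\theta)$, the evolution of a cloud of particles converges weakly to the evolution under
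\[
\partial_tf+v\cdot\nabla f=-\pi(-\partial_\theta^2)^{1/2}f.
\]
\end{thm}

The main result, Theorem~\ref{thm:main}, covers all indices $\alpha=1/s\in(\frac12,2)$ and gives convergence of the velocity as a decorated path.

The main difficulty is that for $\alpha\ge1$ the small deflections are not absolutely summable, and they are strongly correlated near rational directions. We have no useful mixing estimate that is uniform in $\eps$. Instead we prove a variance bound for observables that are divergences (Theorem~\ref{thm:var}). We then write the small deflections as the divergence of a field supported near Diophantine directions, so that the resonances never have to be analysed.

Several ideas come from earlier work. The use of negative curvature and branched covers is from~\cite{Knauf}; see also~\cite{DL}. Splitting a vector field into stable and unstable parts and integrating by parts is Ruelle's method in linear response~\cite{Ruelle}. Here it plays the role of the forward-backward martingale decomposition of~\cite{LZ}. The approximately invariant tori in Section~\ref{sec:small} are in the spirit of the partial barriers of~\cite{MMP}. As in~\cite{TK,CKM}, the limit theorem is reduced to point process convergence and vanishing of small values.

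\vspace{1ex}
Section~\ref{sec:paths} recalls decorated paths and Section~\ref{sec:setup} states the results. Geometric estimates are collected in Section~\ref{sec:pre}, and the variance bound is proved in Section~\ref{sec:var}. Sections~\ref{sec:small} and~\ref{sec:pp} treat small and large deflections respectively. Section~\ref{sec:proof} completes the proof.

\paragraph{Notation}
All estimates are for sufficiently small $\eps$. Set
\[
\rho=\eps^{1/s},\qquad \lambda=\eps^{1/(s+2)},\qquad L=\log(1/\rho),\qquad M=L^A,\qquad \chi(R)=\eps R^{-s},
\]
where $A$ is a large constant. Note that $\chi(\rho)=1$, $\chi(\lambda)=\lambda^2$ and $\rho=\lambda^{1+2/s}$. We write $a\ll b$ or $a=O(b)$ if $|a|\le Cb$, and $a\asymp b$ if $a\ll b\ll a$. We write $a\lesssim b$ if $|a|\le L^Cb$ with $C$ \emph{independent of $A$}. Rotation by $\pi/2$ is denoted by $\perp$. Points of $\T^2$ are represented in $[-\frac12,\frac12]^2$. We fix a smooth $\zeta:\R\to[0,1]$ equal to $1$ on $(-\infty,\frac12]$ and to $0$ on $[1,\infty)$.

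\section{Decorated path space}\label{sec:paths}

We need only the following part of the space $\DD([0,T],\R^2)$ of~\cite{CKM}. Take a c\`adl\`ag path $h$ and, at each jump time $t$, a continuous curve from $h(t^-)$ to $h(t)$. Assume that for each $\delta>0$ only finitely many of these \emph{excursions} have diameter above $\delta$. Inserting them into the graph of $h$ gives a continuous curve $\gamma:[0,1]\to[0,T]\times\R^2$, defined up to parametrisation. A continuous path is a decorated path with no excursions.

By~\cite[Section~8.2]{CKM}, the metric on $\DD$ is the Fr\'echet distance between these curves,
\[
\alpha_\infty(\gamma_1,\gamma_2)=\inf_\tau|\gamma_1\circ\tau-\gamma_2|_\infty,
\]
where $\tau$ runs over increasing homeomorphisms of $[0,1]$.

\section{Dynamical setup and main results}\label{sec:setup}

\subsection{Assumptions}

Fix $s\in(\frac12,2)$. We assume that $V:\T^2\setminus\{0\}\to\R$ is smooth and that, for some $\nu>0$ and all $j\ge0$,
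\begin{equation}\label{eq:ass}
\Delta V>0,\qquad D^j\big(V-|x|^{-s}\big)=O(|x|^{\nu-s-j})\quad\text{as }x\to0.
\end{equation}
These conditions hold in Example~\ref{ex}. They also hold, with $s=1$, for the screened crystal $V=\sum_m e^{-|x-m|}/|x-m|$.

\subsection{The decorated L\'evy process}

For $b\ne0$, let $y_b$ solve the one-centre problem $\ddot y=\frac12\nabla|y|^{-s}$ with $\dot y(-\infty)=(1,0)$ and impact parameter $y\cdot\dot y^\perp=b$. The curve traced by $\dot y_b$ is the \emph{hodograph}. Let $\Theta(b)$ be the total angle through which $\dot y_b$ turns. Then $\Theta$ is odd and bounded, and $|\Theta(b)|\sim c_s|b|^{-s}$ as $|b|\to\infty$, with $c_s>0$.

Let $\{(\tau_i,u_i)\}$ be a Poisson process of unit intensity on $(0,\infty)\times\R$, independent of $\theta(0)$. Since $2s>1$, the formula
\[
\theta_\infty(t)=\theta(0)+\lim_{R\to\infty}\sum_{\tau_i\le t,\ |u_i|\le R}\Theta(u_i)
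\]
defines a symmetric L\'evy process. Its small jumps are asymptotically those of an $\alpha$-stable process, and its generator is the linear Boltzmann operator
\[
\cL g(\theta)=\int_0^\infty\big\{g(\theta+\Theta(b))+g(\theta-\Theta(b))-2g(\theta)\big\}\,db.
\]
Let $p_\infty$ be the path $v(\theta_\infty)$, decorated at time $\tau_i$ by the hodograph $\dot y_{u_i}$ rotated through $\theta_\infty(\tau_i^-)$.

\subsection{Main results}

\begin{thm}\label{thm:main}
Assume~\eqref{eq:ass} and fix $T>0$. Let $(x,p)$ solve~\eqref{eq:fs}, where $(x(0),\theta(0))$ has a fixed probability density on $\T^2\times\bbS^1$. Then, as $\eps\to0$, the process $p_\eps(t)=p(t/\rho)$ converges weakly to $p_\infty$ in $(\DD([0,T],\R^2),\alpha_\infty)$.
\end{thm}

The proof occupies Sections~\ref{sec:pre}--\ref{sec:proof}. We first deduce the kinetic equation.

\begin{cor}\label{cor:B}
Lift $x$ to $\R^2$ and let $(\rho x(0),\theta(0))$ have a fixed probability density $f_0$ on $\R^2\times\bbS^1$. Then the finite-dimensional distributions of $(\rho x(t/\rho),\theta(t/\rho))$ converge to those of the Markov process with generator $v\cdot\nabla+\cL$. In particular, the law at time $t$ converges weakly to the solution of
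\[
\partial_tf+v\cdot\nabla f=\cL f,\qquad f(0)=f_0.
\]
\end{cor}

\begin{proof}
Convergence in $\alpha_\infty$ implies uniform boundedness, and pointwise convergence at times without an excursion. Hence it implies uniform convergence of the displacement $\int_0^tp_\eps$. Approximate $f_0$ in $L^1$ by a finite sum of products $g_1(q)g_2(\theta)$, and each $g_1$ by a function constant on the cells of $\rho\Z^2$. By periodicity, Theorem~\ref{thm:main} applies in each cell.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Coulomb}]
For $s=1$, Rutherford's formula reads $|b|=\frac12\cot(|\Theta|/2)$. Therefore
\[
\cL e^{ik\theta}=-e^{ik\theta}\int_{-\pi}^\pi\frac{1-\cos ku}{4\sin^2(u/2)}\,du=-\pi|k|e^{ik\theta}.\qedhere
\]
\end{proof}

\begin{rmk}
(a) For $s\le\frac12$ we have $\int\Theta^2\,db=\infty$, and for $s\ge2$ a set of orbits of positive measure falls into the centre. So the range of $s$ cannot be enlarged.

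(b) For $s=1$ the hodographs are circular arcs. Thus the excursions are nonlinear, and $p_\eps$ converges in none of the Skorokhod topologies.

(c) Planarity and attraction are essential to the proof. We do not treat the other order of limits, $t\to\infty$ followed by $E\to\infty$, which is the subject of~\cite{Nobbe}.
\end{rmk}

\section{Preliminaries about the Jacobi metric}\label{sec:pre}

\subsection{Regularisation}

Fix $\eta\in(0,1)$ and an integer $N_0$ with $2-2/N_0>s$. We alter the potential in the disc $|x|<\eta\rho$. The alteration is removed at the end of Section~\ref{sec:proof}, and until then constants may depend on $\eta$.

Choose a smooth $W>0$ on $(0,\infty)$ such that $\log W$ is convex in $\log R$ and
\[
W(R)=R^{-s}\ \text{ for }R\ge\eta,\qquad W(R)=CR^{-2+2/N_0}\exp(R^{2/N_0})\ \text{ near }0.
\]
This is possible because $-2+2/N_0<-s$. Set $n^2=1+\eps V$ for $|x|\ge\eta\rho$, and otherwise
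\[
n^2=1+W(|x|/\rho)+\eps(V-|x|^{-s})\big(1-\zeta(|x|/\eta\rho)\big).
\]

The \emph{model metric} on the plane is $n_0^2|dy|^2$, where $n_0^2=1+W(|y|)$. In the complex coordinate $w$ with $y=w^{N_0}$, it equals $N_0^2(|w|^{2N_0-2}+Ce^{|w|^2})|dw|^2$ near $0$. So it is smooth and negatively curved at $w=0$. The curvature is negative elsewhere because $\log(1+W)$ has positive second derivative in $\log R$. If a model geodesic is closest to $0$ at time $t_0$, then comparison with a flat right-angled triangle in the $w$-plane gives
\begin{equation}\label{eq:escape}
1+|y(t)|\gg1+|y(t_0)|+|t-t_0|.
\end{equation}

The Jacobi metric $n^2|dx|^2$ makes $\T^2$ an orbifold with one cone point. Its unit tangent bundle $\Lambda$ is a closed $3$-manifold, with a smooth geodesic flow $\varphi_t$. Let $\E$ denote expectation for the invariant probability measure $\mu\propto n^2dx\,d\theta$. The standard frame on $\Lambda$ consists of $\partial_\theta$ and
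\[
X=n^{-1}\{v\cdot\nabla+(v^\perp\cdot\nabla\log n)\partial_\theta\},\qquad
H=n^{-1}\{v^\perp\cdot\nabla-(v\cdot\nabla\log n)\partial_\theta\}.
\]
All three fields preserve $\mu$. The field $X$ generates $\varphi_t$, and $n^2X$ generates the altered Newtonian flow, with $p=nv$. Define
\[
I_tF=\int_0^{t/\rho}(n^{-2}F)\circ\varphi_u\,du .
\]
This is the integral of $F$ with respect to Newtonian time. By invariance of $\mu$,
\begin{equation}\label{eq:L1}
\E\sup_{t\le T}|I_tF|\ll\rho^{-1}\|F\|_1,\qquad\text{where }\|F\|_1=\int|F|\,dx\,d\theta.
\end{equation}
Since $\|n^2-1\|_1\ll\eps$, it follows that
\begin{equation}\label{eq:time}
\sup_{t\le T}|\rho I_t1-t|\to0\quad\text{in probability.}
\end{equation}

Let $d=|x|+\rho$, and let $K=n^{-2}\Delta\log n$ be minus the curvature. Then
\begin{equation}\label{eq:K}
K\asymp\chi(d)/d^2,\qquad |HK|\ll K/d,
\end{equation}
and the second derivatives of $K$ along the frame are $O(\rho^{-C})$. Indeed, for $|x|\ge C\rho$ we have $\eps\Delta V\asymp\chi(d)/d^2$, which dominates $\eps^2|\nabla V|^2$. On $|x|\le C\rho$, the rescaled metric converges smoothly to the model.

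\subsection{Riccati solutions}

The stable and unstable directions are spanned by $U^\pm=H\pm k^\pm\partial_\theta$, where $k^\pm>0$ and
\[
Xk^+=K-(k^+)^2,\qquad Xk^-=(k^-)^2-K.
\]
On a closed negatively curved surface the functions $k^\pm$ are $C^1$~\cite{HP}. This applies here by passing to a finite smooth cover of the orbifold. Write $k=k^++k^-$. Then
\[
D\varphi_t\,U^\pm=j^\pm_t\,U^\pm\circ\varphi_t,\qquad
j^\pm_t=\exp\Big(\pm\int_0^tk^\pm\circ\varphi_u\,du\Big),\qquad j^+_tj^-_t\;k\circ\varphi_t=k.
\]
Both $j^\pm$ solve $j''=Kj$, and so are convex in $t$. In time integrals we often omit $\circ\,\varphi_t$. Define
\[
c=k+\frac K{k^+}+\frac K{k^-},\qquad
\cD^+=\int_{-\infty}^0\frac{|HK|}k\,j^+_t\,dt,\qquad
\cD^-=\int_0^\infty\frac{|HK|}k\,j^-_t\,dt .
\]
The function $c$ serves as a clock for the expansion, and $\cD^\pm$ control distortion. Each statement below has a time-reversed version with the signs exchanged.

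\begin{lemma}\label{lem:Ric}
\begin{itemize}
\item[(a)] If $u>0$ and $J=\int_0^uK\,dt$, then $(u+J^{-1})^{-1}\le k^-\le u^{-1}+J$. In particular, $\chi(d)/d\ll k^\pm\ll1/d$.
\item[(b)] For all $t$, we have $\int_0^tc=\pm4\log j_t^\pm+O(L)$.
\item[(c)] We have $|U^\pm k^+|\le k\cD^+$ and $|\dv_\mu U^+|\le2\cD^+$. For $t\ge0$, we have $|U^+\log j^+_t|\le j_t^+\,\cD^+\circ\varphi_t$.
\item[(d)] For every $R>0$, we have $\cD^\pm\ll L/R+k^\pm/\chi(R)$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) We have $k^-=|(j^-)'(u)|+\int_0^uKj^-$. Convexity gives $|(j^-)'(u)|\le1/u$, and $1-uk^-\le j^-\le1$ on $[0,u]$. This proves the first claim. For the second, take $u=d/4$ and use~\eqref{eq:K}.

(b) Integrate the identities $K/k^\pm=k^\pm\pm X\log k^\pm$ and $X\log k=k^--k^+$. By (a), $\log k^\pm=O(L)$.

(c) Let $\delta_t=U^\pm(k^+\circ\varphi_t)$. The Riccati equation gives $\delta'=(HK)j^\pm-2k^+\delta$, so
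\[
U^\pm k^+=\int_{-\infty}^0(HK)\,j^\pm_t(j_t^+)^2\,dt.
\]
For $t\le0$ we have $j_t^+\le j_t^-$, and the first bound follows. Next, $\dv_\mu U^+=\partial_\theta k^+=(U^+k^+-U^-k^+)/k$. Finally,
\[
U^+\log j_t^+=\int_0^t(j_u^+)^{-2}\int_{-\infty}^u(HK)(j^+_{u'})^3\,du'\,du .
\]
Since $(j^-/j^+)'=-k/(j^+)^2$, we have $\int_{u'}^\infty(j^+)^{-2}=(j_{u'}^+)^{-2}/k\circ\varphi_{u'}$. Exchanging the integrals gives the third bound.

(d) By~\eqref{eq:K}, $|HK|/k\ll K/(dk)$. Where $d\ge R$, this is $O(c/R)$, and $\int_0^\infty cj^-\ll L$ by (b). Where $d\le R$, it is $O(K/\chi(R))$ by (a), and $\int_0^\infty Kj^-=k^-$.
\end{proof}

\subsection{Diophantine directions}

Let $\varpi(N)=L^{-2}N^{-1}\min\{(\lambda N)^{1/2},(\lambda N)^{-1/2}\}$, which is decreasing in $N$. Define
\[
\cG=\{\vt\in\bbS^1:|m\cdot v(\vt)|\ge\varpi(|m|)\text{ for all }m\in\Z^2\setminus\{0\}\}.
\]
This set is invariant under rotation by $\pi/2$.

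\begin{lemma}\label{lem:Dio}
(a) If $J$ is an arc with $|J|\ge\lambda^{1/2}$, then $|J\setminus\cG|\ll L^{-2}|J|$.

(b) Let $\vt\in\cG$ and $\lambda\le R\le1$. Let $F:\T^2\to\R$ have mean zero, with $|\hat F(m)|\ll|m|^{q-2}(1+R|m|)^{-i}$ for every $i$. Then the mean zero solution of $v(\vt)\cdot\nabla S=F$ satisfies
\[
|D^jS|\lesssim(R/\lambda)^{1/2}R^{1-q-j}\quad\text{whenever }q+j>\tfrac32.
\]
\end{lemma}

\begin{proof}
(a) It is enough to consider primitive $m$. Those with $|m|\asymp N$ exclude arcs of length $O(\varpi(N)/N)$, whose centres are $\gg N^{-2}$ apart. At most $O(1+N^2|J|)$ of these arcs meet $J$. The sum over dyadic $N$ is $O(L^{-2}(\lambda^{1/2}+|J|))$.

(b) The numbers $m\cdot v(\vt)$ with $|m|\le N$ are $\varpi(2N)$-separated. Hence
\[
\sum_{0<|m|\le N}|m\cdot v(\vt)|^{-1}\ll\log(2N)/\varpi(2N).
\]
Now sum the Fourier series dyadically. Since $q+j>\frac32$, the terms with $N\asymp1/R$ dominate.
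\end{proof}

We use (b) twice. Given $\vt\in\cG$, let $\partial_1,\partial_2$ be the derivatives along $v(\vt),v(\vt)^\perp$. Put $V_\lambda=(1-\zeta(|x|/\lambda))V$. Decomposing $V_\lambda$ into dyadic annuli shows that (b) applies with $q=s$ and $R=\lambda$. Since $s>\frac12$, we obtain $S=S_\vt$ with
\begin{equation}\label{eq:S}
\partial_1S=1+\tfrac12\eps V_\lambda-c_0,\qquad |D^jS|\lesssim\lambda^{3-j}\quad(j\ge1),
\end{equation}
where $c_0=1+O(\eps)$ is a constant.

Next, fix a smooth radial probability density $\beta$ supported in $\frac12\le|y|\le1$, and put $\beta_R(x)=R^{-2}\beta(x/R)$. For $\lambda\le R\le\frac12$ we obtain $\Sigma=\Sigma_{\vt,R}$ with
\begin{equation}\label{eq:Sigma}
\partial_1\Sigma=\beta_R-1,\qquad|D^j\Sigma|\lesssim(\lambda R)^{-1/2}R^{-j}\quad(j\ge0).
\end{equation}
The same estimate holds for $\lambda/2\le R\le\lambda$. Note that every line segment of direction $\vt$ and length above $2|\Sigma|_\infty$ comes within $R$ of the lattice.

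\vspace{1ex}
Introduce the local scales and the \emph{regular set}
\[
r=\min\{d,\lambda\},\qquad\kappa=\chi(r)/r,\qquad
\cR=\{|x|\ge\rho,\ \dist(\theta,\cG)\le L^{C_0}\chi(r)\}.
\]
Here $C_0$ is a fixed constant, larger than the exponent of $L$ implicit in~\eqref{eq:S}.

\begin{lemma}\label{lem:flight}
There is a constant $B$ with the following property. Let $\lambda^2\le w\le L^{-B}$, $u=L^{-B}\lambda/w$ and $\vt\in\cG$. Consider a nontrivial orbit segment in $\{|x|\ge\lambda\}$ of duration at most $2u$, on which $|\theta-\vt|\le L^{C_0+1}w$ at some point. Then:
\begin{itemize}
\item[(a)] it advances along $v(\vt)$ at speed $1+o(1)$, and its transverse coordinate varies by at most $\lambda$;
\item[(b)] $\int K\,dt\lesssim\lambda$ along the segment;
\item[(c)] its endpoints do not both lie on $\{|x|=\lambda\}$.
\end{itemize}
\end{lemma}

\begin{proof}
In this proof the exponents in $\lesssim$ do not depend on $B$. We use Newtonian time, which is legitimate since $n=1+O(\lambda^2)$. By~\eqref{eq:S}, $\xi=p_2-\partial_2S$ satisfies
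\[
\dot\xi=(1-p_1)\partial_1\partial_2S-p_2\partial_2^2S .
\]
So $|\dot\xi|\lesssim\lambda(|\xi|+\lambda^2)$ as long as $|p_2|\le\frac12$. Since $u\le L^{-B}/\lambda$, Gronwall's inequality gives $|p-v(\vt)|\lesssim w$ throughout if $B$ is large. This proves (a).

For (b), note that $K\ll\eps\Delta V=2\partial_1\Delta S$ and $|\partial_1\Delta S-\frac d{dt}\Delta S|\lesssim w$. Hence $\int K\lesssim\lambda+uw\lesssim\lambda$.

For (c), suppose that the endpoints lie on circles whose centres in $\R^2$ differ by $m\in\Z^2$. By (a), $|m|\ll L^{-B}/\lambda$ and $|m\cdot v(\vt)^\perp|\le3\lambda$. If $m\ne0$ then $\varpi(|m|)\gg L^{B/2-2}\lambda$, which is a contradiction for large $B$. If $m=0$, the segment has length $O(\lambda)$. But
\begin{equation}\label{eq:convex}
(|x|^2)^{\cdot\cdot}=2n^2+x\cdot\nabla n^2\ge1\quad\text{when $|x|<\tfrac12$ and $\chi(d)$ is small,}
\end{equation}
so $|x|$ cannot be minimal at both ends.
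\end{proof}

\begin{prop}\label{prop:reg}
On $\cR$ we have $k\gtrsim\kappa$ and $\min\{k^+,k^-\}\lesssim\kappa$. Consequently $c\gtrsim\kappa+K/\kappa$ on $\cR$.
\end{prop}

\begin{proof}
Let $w=\chi(r)$. If $w>L^{-B}$, both bounds follow from Lemma~\ref{lem:Ric}(a). Otherwise take $u$ as in Lemma~\ref{lem:flight}, and note that $1/u\lesssim\kappa$ and $\lambda\le\kappa$.

We start with the upper bound. If $|x|>\lambda$, then by Lemma~\ref{lem:flight}(c) the orbit stays in $\{|x|\ge\lambda\}$ for time $u$ in at least one time direction. If $|x|\le\lambda$, choose a time direction in which $|x|$ increases. By~\eqref{eq:convex}, $|x(t)|^2\ge|x(0)|^2+t^2/2$ until $|x|=\lambda$. Up to that moment $\int K\ll\kappa$, and $\theta$ changes by $O(w)$. By Lemma~\ref{lem:flight}(c), the orbit then stays in $\{|x|\ge\lambda\}$ for a further time $u$. In both cases, Lemmas~\ref{lem:flight}(b) and~\ref{lem:Ric}(a) give $\min k^\pm\lesssim\kappa$.

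The lower bound follows from Lemma~\ref{lem:Ric}(a) if $d\le2\lambda$. Otherwise $\kappa=\lambda$ and $u=L^{-B}/\lambda$. By~\eqref{eq:Sigma}, there is $R\lesssim\lambda$ with $R\ge\lambda$ such that every segment of length $u/2$ with direction in $\cG$ comes within $R$ of the lattice. By Lemma~\ref{lem:flight}(a), the orbit reaches $\{|x|\le2R\}$ by time $u$. Hence $\int_0^{2u}K\gg\chi(R)/R\gtrsim\lambda$, and so $k^-\gtrsim\lambda$.
\end{proof}

\section{A variance estimate for divergences}\label{sec:var}

For a function $a=a(x)\ge0$, write $g=\cO(a)$ if
\[
|g|+r|\nabla g|+\chi(r)|\partial_\theta g|\lesssim a .
\]
Such bounds can be multiplied. For $|x|\ge\rho$ we have $v=\cO(1)$, $n^{\pm1}=\cO(1)$ and $\nabla\log n=\cO(\chi(d)/d)$. Also $\chi(d)/d\le\kappa$. The symbol $\dv$ without a subscript denotes the Euclidean divergence in $x$.

\begin{thm}\label{thm:var}
Let $P:\T^2\times\bbS^1\to\R^2$ and $Q:\T^2\times\bbS^1\to\R$ be smooth and supported in $\cR$. Suppose that $a$ and the $C^2$ norms of $P,Q$ are $O(\rho^{-C})$, and that
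\[
P\cdot v^\perp=\cO(a),\qquad P\cdot v=\cO\big(a\kappa d/\chi(d)\big),\qquad Q=\cO(a\kappa).
\]
(The conditions on $P$ hold in particular if $P=\cO(a)$.) Then
\[
\E\sup_{t\le T}\big|I_t(\dv P+\partial_\theta Q)\big|^2\lesssim\rho^{-1}\int_{\T^2}\frac{a^2\,dx}{r^2(\kappa+K/\kappa)}+|P|_\infty^2+\rho .
\]
\end{thm}

\begin{proof}
\textbf{Step 1: splitting.}
Let $Y=n^{-2}(P\cdot\nabla+Q\partial_\theta)$, so that $\dv_\mu Y=n^{-2}(\dv P+\partial_\theta Q)$. Write $Y=Y_0X+Y_1H+Y_2\partial_\theta$. Then $Y_0=P\cdot v/n$, $Y_1=P\cdot v^\perp/n=\cO(a)$ and
\[
Y_2=n^{-2}\{Q-(P\cdot v)\,v^\perp\cdot\nabla\log n+(P\cdot v^\perp)\,v\cdot\nabla\log n\}=\cO(a\kappa).
\]
Put $Y^\pm=(k^\mp Y_1\pm Y_2)/k$ and $f^\pm=\dv_\mu(Y^\pm U^\pm)$. Then
\[
\dv_\mu Y=XY_0+f^++f^-.
\]
The first term contributes $O(|P|_\infty^2)$. By time reversal it is enough to treat $f^+$. Using the formula for $\dv_\mu U^+$ in the proof of Lemma~\ref{lem:Ric}(c), we find
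\begin{equation}\label{eq:f+}
kf^+=k^-U^+Y_1+U^+Y_2+Y^-\,U^+k^--Y^+\,U^-k^+ .
\end{equation}

If $g=\cO(a)$, then $|U^+g|\lesssim(a/r)(1+k^+/\kappa)$. Also $|Y^\pm|\lesssim a(k^\mp+\kappa)/k$, and Lemma~\ref{lem:Ric}(d) with $R=r$ gives $\cD^\pm\lesssim r^{-1}(1+k^\pm/\kappa)$. On $\cR$, Proposition~\ref{prop:reg} gives $\kappa/k\lesssim1$ and $k^+k^-/k\lesssim\kappa$. Together with Lemma~\ref{lem:Ric}(c), these yield
\begin{equation}\label{eq:F}
|f^+|+|Y^+|\cD^+\lesssim F,\qquad\text{where }F=(a/r)\mathbf 1_\cR .
\end{equation}

\noindent\textbf{Step 2: smoothing.}
We claim that there is a $C^1$ function $\tilde f$ with $|f^+-\tilde f|=O(\rho^i)$ for every $i$, and $|U^+\tilde f|\le\rho^{-C}$. The only factors in~\eqref{eq:f+} that need not be $C^1$ are
\[
\frac{U^+k^-}k=\int_0^\infty\frac{HK}k\,j_t^-\,dt,\qquad
\frac{U^-k^+}k=\int_{-\infty}^0\frac{HK}k\,j_t^+\,dt.
\]
Define $\tilde f$ by restricting these integrals to $|t|\le\rho^{-3}$. Since $k^\pm\gg\eps\ge\rho^2$, the error is smaller than every power of $\rho$.

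By Lemma~\ref{lem:Ric}, the functions $U^+k^\pm$ are $O(\rho^{-C})$. So for $-\rho^{-3}\le t\le0$, where $j_t^+\le1$, the integrand has $U^+$-derivative $O(\rho^{-C})$. For $t\ge0$, write $j_t^-=k/(j_t^+\,k\circ\varphi_t)$. By Lemma~\ref{lem:Ric}(c), the integrand has $U^+$-derivative $O(\rho^{-C}j_t^+j_t^-)$, which is again polynomial in $1/\rho$. This proves the claim.

\vspace{1ex}
\noindent\textbf{Step 3: correlations.}
For $t\ge0$, let $\zeta_t=\zeta(L^{-2}\log j_t^+)$. Since $\varphi_t$ preserves $\mu$,
\[
f^+\circ\varphi_t=\dv_\mu\big((Y^+\circ\varphi_t)\,U^+/j_t^+\big).
\]
Integration by parts gives
\[
\E\big[\tilde f(1-\zeta_t)\,f^+\circ\varphi_t\big]
=-\E\Big[\frac{Y^+\circ\varphi_t}{j_t^+}\big\{(1-\zeta_t)U^+\tilde f-\tilde f\,U^+\zeta_t\big\}\Big].
\]
The first term on the right is $O(\rho^{-C}e^{-L^2/2})$. We estimate the second by Lemma~\ref{lem:Ric}(c) and~\eqref{eq:F}. Adding the part weighted by $\zeta_t$, we obtain
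\[
\big|\E[f^+\,f^+\circ\varphi_t]\big|\lesssim\E\big[F\;F\circ\varphi_t\,\mathbf 1_{\{\log j_t^+\le L^2\}}\big]+\rho^4 .
\]
Now use
\[
2F\;F\circ\varphi_t\le\frac{F^2}c\;c\circ\varphi_t+c\;\frac{F^2}c\circ\varphi_t.
\]
By Lemma~\ref{lem:Ric}(b), the integral of $c$ over an orbit segment with expansion at most $e^{L^2}$ is $O(L^2)$. We apply this forwards in time for the first term and, using invariance of $\mu$, backwards for the second. This gives
\[
\int_0^{T/\rho}\big|\E[f^+\,f^+\circ\varphi_t]\big|\,dt\lesssim\sigma^2,\qquad\text{where }\sigma^2=\E[F^2/c]+\rho^2 .
\]

Thus $\E|\int_t^{t'}f^+|^2\lesssim(t'-t)\sigma^2$ for $0\le t\le t'\le T/\rho$. Divide $[0,T/\rho]$ dyadically, down to intervals on which $\int|f^+|\le\rho$. This takes $O(L)$ generations. Apart from a piece of one smallest interval, each $[0,t]$ is a union of at most one interval per generation. By Cauchy--Schwarz, $\E\sup_t|\int_0^tf^+|^2\lesssim\sigma^2/\rho$. The lower bound on $c$ in Proposition~\ref{prop:reg} completes the proof.
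\end{proof}

\section{Vanishing small values}\label{sec:small}

In Newtonian time, $\dot\theta=v^\perp\cdot\nabla n$. We show that only the part of this near the lattice matters. Let
\[
\zeta_M=\zeta(|x|/M\rho),\qquad f_M=v^\perp\cdot\nabla\big(\zeta_M(n-1)\big).
\]
We lift $\theta$ continuously to $\R$ along orbits that miss the cone point.

\begin{prop}\label{prop:small}
If $A$ is large enough, then $\sup_{t\le T}|\theta\circ\varphi_{t/\rho}-\theta-I_tf_M|\to0$ in probability.
\end{prop}

\begin{proof}
We construct a function $G$ close to $\theta$ that is locally constant outside $\cR$, together with $P,Q$ such that
\begin{equation}\label{eq:XG}
n^2XG=\dv P+\partial_\theta Q\qquad\text{for }|x|\ge\rho.
\end{equation}

\noindent\textbf{Step 1: one approximately invariant torus.}
Fix a smooth even probability density $\omega$ supported in $[-1,1]$, and put $\sigma(\xi)=\int_{-\infty}^{\xi/\lambda^2}\omega$. For $\vt\in\cG$, replace $S_\vt$ by $S=S_\vt-\zeta(|x|/\lambda)(S_\vt-S_\vt(0))$. Then $S$ is constant for $|x|\le\lambda/2$, is unchanged for $|x|\ge\lambda$, and satisfies the bounds in~\eqref{eq:S}. In the coordinates associated with $\vt$, set
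\[
\xi_\vt=\theta-\vt-\partial_2S,\qquad Z=nv-(c_0,\xi_\vt)-\nabla S,\qquad
P_\vt=\sigma'(\xi_\vt)Z^\perp,\qquad Q_\vt=P_\vt\cdot\nabla\partial_2S .
\]
The operator $\tilde\nabla=\nabla+(\nabla\partial_2S)\partial_\theta$ annihilates $\xi_\vt$. Therefore
\[
\dv P_\vt+\partial_\theta Q_\vt=\tilde\nabla\cdot P_\vt
=\sigma'(\xi_\vt)\{v^\perp\cdot\nabla n-n\,v\cdot\nabla\partial_2S\}=n^2X\sigma(\xi_\vt).
\]
On the support of $P_\vt$ we have $|\theta-\vt|\lesssim\lambda^2$. For $|x|\ge\lambda$, it then follows from~\eqref{eq:S} that
\[
Z=\big(n\cos(\theta-\vt)-1-\tfrac12\eps V,\ \ n\sin(\theta-\vt)-(\theta-\vt)\big)=\cO(\lambda^4).
\]
For $\lambda/2\le|x|\le\lambda$, we have $Z=\cO(\lambda^2)$.

\vspace{1ex}
\noindent\textbf{Step 2: superposition.}
Partition $\bbS^1$ into arcs with lengths in $[\lambda^{1/2},2\lambda^{1/2}]$. By Lemma~\ref{lem:Dio}(a), there is $g:\bbS^1\to[0,2]$ that vanishes off $\cG$ and has mean $1$ on each arc. Define
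\[
G=\int_\R g(\vt)\{\sigma(\xi_\vt)-\mathbf 1_{\{\vt<0\}}\}\,d\vt,\qquad(P,Q)=\int_\R g(\vt)(P_\vt,Q_\vt)\,d\vt .
\]
Then $G-\theta$, $P$ and $Q$ are periodic in $\theta$. Moreover~\eqref{eq:XG} holds and $G-\theta=O(\lambda^{1/2})$. At a given point, the values of $\vt$ that contribute to $P,Q$ have measure $\lesssim\lambda^2$, while $\sigma'(\xi_\vt)=\cO(\lambda^{-2})$ for $|x|\ge\lambda/2$. Hence in that region
\begin{equation}\label{eq:a}
P=\cO(a),\quad Q=\cO(a\kappa),\qquad\text{where }
a=\begin{cases}\lambda^4&\text{if }|x|>\lambda,\\ \chi(d)&\text{if }|x|\le\lambda.\end{cases}
\end{equation}

For $|x|\le\lambda/2$, we have $G=G_0(\theta)$, $Q=0$ and $P=(n-1)G_0'v^\perp+P_*(\theta)$. Here
\[
0\le G_0'\le2,\qquad G_0''\ll\lambda^{-2},\qquad P_*\ll\lambda^2,\qquad P_*'\ll1,
\]
and $G_0'$ and $P_*$ are supported within $\lambda^2$ of $\cG$.

\vspace{1ex}
\noindent\textbf{Step 3: smoothing near the centre.}
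For small $|x|$, the function $G_0'$ varies too quickly for~\eqref{eq:a} to hold. So we smooth it on the scale $h=\chi(|x|)\zeta(4|x|/\lambda)$. For $\rho\le|x|\le\lambda/2$, redefine
\begin{gather*}
G=\int G_0(\theta+hu)\omega(u)\,du,\qquad\Gamma(h,\theta)=\int G_0(\theta+hu)\,u\,\omega(u)\,du,\\
P=\Big\{(n-1)G_\theta-\int_0^h\Gamma(h',\theta)\,dh'\Big\}v^\perp+P_*,\qquad
Q=\Gamma\,v\cdot\nabla h-(n-1)\Gamma_\theta\,v^\perp\cdot\nabla h,
\end{gather*}
where the subscripts $\theta$ and $h$ denote partial derivatives. Nothing changes for $|x|\ge\lambda/4$, where $h=0$. Since $G_h=\Gamma_\theta$ and $\partial_\theta v^\perp=-v$,
\[
\dv P+\partial_\theta Q=G_\theta\,v^\perp\cdot\nabla n+n\Gamma_\theta\,v\cdot\nabla h=n^2XG .
\]
So~\eqref{eq:XG} still holds. As $\omega$ is even, we still have $G-\theta=O(\lambda^{1/2})$, and $\Gamma=O(h)$.

The first derivatives of $G$ and $\Gamma$ in $(h,\theta)$ are $O(1)$. Their second derivatives are $O(\min\{\lambda^{-2},h^{-1}\})=O(1/\chi(d))$. Also $\nabla h=\cO(\kappa)$. Therefore~\eqref{eq:a} now holds for all $|x|\ge\rho$, and in this region $P$ and $Q$ are supported in $\cR$.

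\vspace{1ex}
\noindent\textbf{Step 4: cutting off.}
Combining~\eqref{eq:XG} with $n^2X\theta=\dv((n-1)v^\perp)$ gives
\[
n^2X\{\theta+(1-\zeta_M)(G-\theta)\}=f_M+\dv\big((1-\zeta_M)P\big)+\partial_\theta\big((1-\zeta_M)Q\big)+e,
\]
where $e=\nabla\zeta_M\cdot\{P-(n-1)v^\perp-(G-\theta)nv\}$. On the support of $\nabla\zeta_M$ we have $h\asymp M^{-s}$ and $G_\theta-1=O(\lambda^{1/2}/h)$. So the expression in braces is $O(M^{-2s})$, and $\|e\|_1\ll\rho M^{1-2s}$. By~\eqref{eq:L1}, the contribution of $e$ tends to zero.

We apply Theorem~\ref{thm:var} to the two middle terms, with $a$ restricted to $|x|\ge M\rho/2$. For $|x|\le\lambda$ we have $K/\kappa\asymp1/d$, and elsewhere $r=\kappa=\lambda$. Therefore
\[
\int\frac{a^2\,dx}{r^2(\kappa+K/\kappa)}\ll\int_{M\rho/2}^\infty\chi(u)^2\,du+\lambda^5\ll\rho M^{1-2s},
\]
where we used $\lambda^5=\rho(\lambda/\rho)^{1-2s}$. Also $|(1-\zeta_M)P|_\infty\lesssim M^{-s}$. The resulting bound is $\lesssim M^{1-2s}$, which tends to zero if $A$ is large.
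\end{proof}

\section{Point process convergence}\label{sec:pp}

\subsection{The rate of collisions}

\begin{prop}\label{prop:LLN}
If $A$ is large enough, then for every $T>0$ we have $\sup_{t\le T}|\rho I_t\beta_{M\rho}-t|\to0$ in probability.
\end{prop}

\begin{proof}
Call $F$ \emph{negligible} if $\sup_{t\le T}|\rho I_tF|\to0$ in probability. By~\eqref{eq:time}, we must show that $\beta_{M\rho}-1$ is negligible. By~\eqref{eq:L1}, we may discard terms that tend to zero in $L^1$. Let $R_i=2^iM\rho$, and choose $J\ll L$ with $R_J\in(\lambda/2,\lambda]$.

For $i<J$, write $\beta_{R_i}-\beta_{R_{i+1}}=\dv\Pi_i$, where $\Pi_i=\cO(1/d)$ is a radial field supported in $R_i/2\le|x|\le2R_i$. Choose smooth $g_i:\bbS^1\to[0,1]$ equal to $1$ on $\cG$ and supported within $\chi(R_i)$ of $\cG$, with $j$th derivative $O(\chi(R_i)^{-j})$. Put $P=\sum_ig_i\Pi_i$. By Lemma~\ref{lem:Dio}(a),
\[
\|\beta_{M\rho}-\beta_{R_J}-\dv P\|_1\ll JL^{-2}\to0.
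\]
Apply Theorem~\ref{thm:var} with $a=1/d$ on $M\rho/2\le|x|\le\lambda$, and $a=0$ elsewhere. It gives $\E\sup_t|\rho I_t\dv P|^2\lesssim1/M$. So $\beta_{M\rho}-\beta_{R_J}$ is negligible if $A$ is large.

For the remaining term, let $\sigma$ be as in Section~\ref{sec:small} and put
\[
P=\big(1-\zeta(L^B|x|/\lambda)\big)\int_\cG\sigma'(\theta-\vt)\,\Sigma_{\vt,R_J}(x)\,v(\vt)\,d\vt .
\]
By~\eqref{eq:Sigma} and Lemma~\ref{lem:Dio}(a), $\|\beta_{R_J}-1-\dv P\|_1\to0$ for a sufficiently large constant $B$. On the support of $P$ we have $r\gtrsim\lambda$, $P\cdot v=\cO(1/\lambda)$ and $P\cdot v^\perp=\cO(\lambda)$. So we can take $a=\lambda+\lambda^{-2}\chi(d)/d$ there. Theorem~\ref{thm:var} gives
\[
\E\sup_t|\rho I_t\dv P|^2\lesssim\rho\Big(\lambda^{-1}+\lambda^{-5}\int\chi(d)\,dx\Big)\ll\lambda^{2/s}+\lambda^{s+2/s-2}.
\]
Both exponents are positive, so $\beta_{R_J}-1$ is negligible.
\end{proof}

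From now on $A$ is fixed so that Propositions~\ref{prop:small} and~\ref{prop:LLN} hold.

\subsection{Independence of impact parameters}

Let $\ell=\rho^{1-\delta}$, where $\delta>0$ is small. Below, $\rho^\gamma$ denotes a positive power of $\rho$ that may change from line to line. Near the origin, define
\[
x_\parallel=x\cdot v,\qquad b=\rho^{-1}n\,x\cdot v^\perp .
\]

\begin{lemma}\label{lem:model}
If $\delta$ is small enough, every orbit segment in $\{|x|\le3\ell\}$ has duration $O(\ell)$. After rescaling by $1/\rho$, it stays within $\rho^\gamma$ of a model geodesic in the unit tangent bundle, and $b$ varies by at most $\rho^\gamma$.
\end{lemma}

\begin{proof}
By~\eqref{eq:ass}, the two rescaled geodesic fields differ by $O(\rho^{\nu-C\delta})$ on $|y|\ll\rho^{-\delta}$. By~\eqref{eq:escape}, model geodesics leave this region in time $O(\rho^{-\delta})$, and their curvature $-K_0$ satisfies $\int(1+|t-t_0|)K_0\,dt\ll1$. So Jacobi fields grow at most linearly in $|t-t_0|$, and the derivative of the model flow in this region is $O(\rho^{-2\delta})$. Nonlinear variation of constants now bounds the distance between the two orbits by $O(\rho^{\nu-C'\delta})$. Finally, angular momentum is conserved in the model.
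\end{proof}

A \emph{crossing} is a time at which the orbit meets $\{x_\parallel=-\ell,\ |b|<3M\}$. Crossings are transverse, since $Xx_\parallel=1+O(\rho^\gamma)$ there. By invariance of $\mu$, for each interval $J$,
\begin{equation}\label{eq:flux}
\E\,\#\{\text{crossings in $[0,T/\rho]$ with $b\in J$}\}\ll T|J|.
\end{equation}
A \emph{collision} is a crossing with $|b|<2M$. Let $0<t_1<t_2<\cdots$ be the collision times and $b_1,b_2,\dots$ the corresponding values of $b$. If there is no $i$th collision, set $t_i=\infty$ and $b_i=0$.

By Lemma~\ref{lem:model}, each passage through $\{|x|\le3\ell\}$ that reaches $\{|x|\le M\rho\}$ contains exactly one collision. Such a passage contributes $O(1/M)$ to $\rho I_t\beta_{M\rho}$. Put $N=\lceil4M(T+1)\rceil$. By Proposition~\ref{prop:LLN}, there is a constant $T'$ such that
\begin{equation}\label{eq:T'}
\mu(t_N\le T'/\rho)\to1.
\end{equation}

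\begin{prop}\label{prop:chaos}
Fix $B>0$. Let $z$ be the initial point, with law $\mu$. Let $u_1,\dots,u_N$ be uniform on $[-2M,2M]$, independent of each other and of $z$. Then
\[
\E\,\Phi(z,b_1,\dots,b_N)-\E\,\Phi(z,u_1,\dots,u_N)\to0,
\]
uniformly over $C^1$ functions $\Phi$ on $\T^2\times\bbS^1\times[-2M,2M]^N$ with $|\Phi|\le1$ and $|D\Phi|\le L^B$.
\end{prop}

\begin{proof}
Averaging over the variables one at a time, starting with the last, gives
\[
\Phi(z,b_1,\dots,b_N)-\E_u\Phi(z,u_1,\dots,u_N)=\sum_{i=1}^N\Phi_i(z,b_1,\dots,b_i).
\]
Each $\Phi_i$ has mean zero in its last variable, and all partial sums are bounded by $2$. Let $\hat\Phi_i$ be the primitive of $\Phi_i$ in the last variable that vanishes at $\pm2M$. Extend both functions by zero.

We introduce cutoffs to remove discontinuities. Let $\psi:\R\to[0,1]$ be smooth with $\psi'\ll L$. We require $\psi=0$ within $1/L$ of $\pm2M$, and $\psi=1$ at distance more than $2/L$ from these points. Define
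\[
\Psi_t=\big(1-\zeta(L|x|)\big)\prod\psi(b),
\]
where $x$ is the initial position and the product is over the crossings in $(0,t)$. Let $g\ge0$ be smooth and supported in $(-2\ell,-\ell)$, with $\int g=1$, $g\ll\ell^{-1}$ and $g'\ll\ell^{-2}$. For fixed $i$ and $t$, consider
\[
F_t=\Psi_t\,\mathbf 1_{\{t_{i-1}<t\le t_i\}}\;g(x_\parallel\circ\varphi_t)\;\hat\Phi_i(z,b_1,\dots,b_{i-1},b\circ\varphi_t),
\]
where $t_0=0$. On its support there is no crossing at time $0$ or $t$, and no earlier crossing with $|b|=2M$. So the collision data vary smoothly there, and $F_t$ is Lipschitz on $\Lambda$. The field $U=U^+/j_t^+$ is the pullback of $U^+$ by $\varphi_t$. Hence
\begin{equation}\label{eq:ibp}
\E\big[\rho\,UF_t+\rho\,F_t\,(\dv_\mu U^+)\circ\varphi_t\big]=0 .
\end{equation}

On the support of $F_t$, the point $\varphi_tz$ lies in $\cB=\{-2\ell\le x_\parallel\le-\ell,\ |b|\le3M\}$, and $\mu(\cB)\ll M\ell\rho$. By~\eqref{eq:convex}, backward orbits from $\cB$ recede from the origin until $|x|=\frac12$. So Lemma~\ref{lem:Ric}(a) gives $\ell k^+\ll\ell+\chi(\ell)\ll\rho^\gamma$ on $\cB$. The formula for $H$ then shows that on $\cB$
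\[
\rho\,U^+b=1+O(\rho^\gamma),\qquad U^+x_\parallel=O(1),\qquad\rho\,Xb=O(1).
\]
Also, Lemma~\ref{lem:Ric}(c,d) with $R=\rho^{1-\delta/3}$ gives $\rho\dv_\mu U^+\ll L\rho^{\delta/3}$ on $\cB$.

Next we check that $\rho U$ hardly changes the past. At time $0$ we have $|x|\ge1/(2L)$, so $\rho U(x,\theta)=O(\rho L)$. At a crossing at time $t'<t$, the bounds just displayed show that the recorded value of $b$ has $\rho U$-derivative $O(j_{t'}^+/j_t^+)$. After time $t'$ the orbit passes within $4M\rho$ of the lattice, where $k^+\gg M^{-1-s}/\rho$. It then needs time at least $\ell/4$ to reach $\cB$ again. Since $j^+$ is increasing and convex, $j_{t'}^+/j_t^+\le\rho^\gamma$.

Powers of $L$ can be absorbed into $\rho^\gamma$. So the integrand in~\eqref{eq:ibp} equals
\[
\Psi_t\,\mathbf 1_{\{t_{i-1}<t\le t_i\}}\,g(x_\parallel\circ\varphi_t)\,\Phi_i(z,b_1,\dots,b_{i-1},b\circ\varphi_t)+O(\rho^\gamma\ell^{-1})\,\mathbf 1_\cB\circ\varphi_t .
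\]
Integrate over $0\le t\le T'/\rho$. During a traversal of $\cB$ we have $\int g\,dt=1+O(\rho^\gamma)$, and $b$ varies by at most $\rho^\gamma$. We may ignore traversals that end with $|b|$ within $\rho^\gamma$ of $2M$, or that are in progress at time $T'/\rho$. Indeed, by~\eqref{eq:flux} their expected number is $O(\rho^\gamma)$. We conclude that
\[
\E\big[w_i\,\Phi_i(z,b_1,\dots,b_i)\big]=O(\rho^\gamma),\qquad\text{where }w_i=\Psi_{t_i}\mathbf 1_{\{t_i\le T'/\rho\}}.
\]
Since $N\rho^\gamma\to0$, it follows that $\E\sum_iw_i\Phi_i\to0$.

The weights $w_i\in[0,1]$ are nonincreasing in $i$, so $|\sum_iw_i\Phi_i|\le2$ by summation by parts. By~\eqref{eq:flux} and~\eqref{eq:T'}, they all equal $1$ with probability tending to $1$. Hence $\E\sum_i\Phi_i\to0$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

In Steps 1--3 we work with the regularised system, the measure $\mu$ and geodesic time. Let $p_\infty^\eta$ be defined like $p_\infty$, but using the hodographs of the model.

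\vspace{1ex}
\noindent\textbf{Step 1: coupling.}
Proposition~\ref{prop:chaos} says that the bounded Lipschitz distance between two laws tends to zero, even after the Euclidean metric is multiplied by $L^B$. Then so does the Prokhorov distance. By Strassen's theorem~\cite[Section~11.6]{Dudley}, there is a coupling in which
\[
|z-z'|+\max_{i\le N}|b_i-u_i|\le L^{-B}
\]
with probability tending to $1$. Here $z',u_1,\dots,u_N$ are independent, and $z'$ has law $\mu$. With probability tending to $1$, we also have $|x(0)|>3\ell$ and $|u_i|\ge1/L$ for all $i$.

Along the model orbit with impact parameter $b$, define the following integrals in Newtonian time:
\[
\Theta_M(b)=\int v^\perp\cdot\nabla\big(\zeta(|y|/M)(n_0-1)\big)\,dt,\qquad B_M(b)=\int\beta_M(y)\,dt .
\]
Model orbits with $|b|\ge1/(2L)$ stay at distance at least $L^{-C}$ from the origin. By the derivative bound in the proof of Lemma~\ref{lem:model}, these integrals and their partial integrals depend on such an orbit with Lipschitz constant a power of $L$. Take $B$ large. Then, by Lemma~\ref{lem:model}, the $i$th collision contributes $\Theta_M(u_i)+o(1/N)$ to $I_tf_M$, and $B_M(u_i)+o(1/N)$ to $\rho I_t\beta_{M\rho}$.

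\vspace{1ex}
\noindent\textbf{Step 2: collision times.}
The Liouville measure of the model is $dy\,d\theta=db\,d\theta_{\rm in}\,dt$, where $\theta_{\rm in}$ is the incoming direction. Hence $\int B_M\,db=1$. The variables $B_M(u_i)$ are therefore independent, are $O(1/M)$, and have mean $1/(4M)$. Kolmogorov's inequality and Proposition~\ref{prop:LLN} give
\[
\max_{i\le N}|\rho t_i-i/(4M)|\to0\quad\text{in probability.}
\]
By the Poisson approximation to the binomial law, the points $(\rho t_i,u_i)$ converge on $[0,T]\times[-R,R]$ to a Poisson process of unit intensity, for every $R$. The convergence is joint with $z$, and the limit is independent of $z$.

\vspace{1ex}
\noindent\textbf{Step 3: the decorated path.}
Fix $R\ge1$, and call the $i$th collision \emph{strong} if $|u_i|\le R$. Along a model orbit with $|b|\ge1$, estimate~\eqref{eq:escape} shows that $n_0-1$ and all partial integrals of $\Theta_M$ are $O(|b|^{-s})$. Since $\Theta_M$ is odd, Doob's inequality gives
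\[
\E\max_{j\le N}\Big|\sum_{i\le j}\Theta_M(u_i)\mathbf 1_{\{|u_i|>R\}}\Big|^2\ll R^{1-2s}.
\]
Also $n-1=O(M^{-s})$ for $|x|\ge M\rho$.

By Proposition~\ref{prop:small}, the velocity between strong collisions is therefore uniformly close to the unit vector obtained from $\theta(0)$ by adding the strong deflections. A strong collision lasts for a rescaled time $o(1)$. During it, by Lemma~\ref{lem:model}, the velocity follows the hodograph of $u_i$, rotated through the incoming direction, up to an error $o(1)$.

Let $p^R_\eps$ be the decorated step path built from $\theta(0)$ and the strong points $(\rho t_i,u_i)$ alone. We have shown that $\alpha_\infty(p_\eps,p_\eps^R)\to0$ in probability as $\eps\to0$ and then $R\to\infty$. The same truncation of the Poisson process approximates $p_\infty^\eta$, by the same variance bound. Hodographs depend continuously on $b\ne0$, so by Step~2 the truncated paths converge for each $R$. By~\cite[Theorem~3.2]{Billingsley}, $p_\eps$ converges weakly to $p_\infty^\eta$, jointly with $z$.

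\vspace{1ex}
\noindent\textbf{Step 4: return to the original system.}
The horizon $T$ is arbitrary, and almost surely the limit has no excursion at time $T$. So by~\eqref{eq:time} we may replace geodesic time by Newtonian time. Since $\|n^2-1\|_1\to0$, we may also replace $\mu$ by normalised Lebesgue measure.

The flow~\eqref{eq:fs} preserves $dx\,d\theta$. Its flux into the disc $|x|\le\eta\rho$ is $O(\rho\eta^{1-s/2})$, with a constant independent of $\eta$. Letting $\eta\to0$ shows that almost every orbit avoids the singularity. The same bound shows that the original and regularised orbits agree up to time $T/\rho$ outside a set of measure $O(\eta^{1-s/2})$.

The true and model hodographs agree when $|b|\ge\eta(1+\eta^{-s})^{1/2}$. So $p_\infty^\eta=p_\infty$ outside an event of probability $O(\eta^{1-s/2})$. Letting $\eta\to0$ proves the theorem for Lebesgue measure, jointly with the initial point $z$.

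Joint convergence allows us to reweight by any continuous density in $z$. Approximation in $L^1$ then gives every initial density. \qed

\end{document}
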